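\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[prop]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bD}{{\mathbb D}}
\newcommand{\bG}{{\mathbb G}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bT}{{\mathbb T}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\sE}{{\mathsf E}}
\newcommand{\dra}{\dashrightarrow}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Pic}{Pic}
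\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Galois unirationality]{Galois unirationality: Obstructions and examples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n\ge 3$, we construct unirational complex varieties that are not birational to quotients of rational varieties by finite groups.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec.intro}

Let $V$ be a complex algebraic variety of dimension $n$. A \emph{cover} of $V$ is a dominant, generically finite rational map $X\dra V$; it is \emph{Galois} if the extension of function fields is Galois. Thus $V$ is unirational when it has a cover by $\bP^n$. It is called \emph{Galois unirational} when it has a Galois cover by $\bP^n$, i.e., when
$$
\bC(V)\cong \bC(x_1,\dots,x_n)^G
$$
for some finite subgroup $G$ of the Cremona group $\Bir(\bP^n)$.

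For $n\le 2$, both properties are equivalent to rationality. In higher dimensions, several of the best known nonrational unirational varieties are Galois unirational:
\begin{itemize}
\item smooth cubic threefolds \cite{CG},
\item the threefolds of Artin and Mumford \cite{AM},
\item the counterexamples to Noether's problem \cite{saltman}.
\end{itemize}
Bogomolov and Tschinkel \cite{BT} compare quotients of rational varieties with general unirational varieties, and Trepalin \cite{trepcubic}, \cite{trepdp} studies Galois unirational surfaces over nonclosed fields. Over $\bC$, the basic question has, to our knowledge, remained open: {\it Is every unirational variety Galois unirational?}

The closest results come from attempts to disprove unirationality. Pukhlikov showed that divisorially canonical primitive Fano varieties have no rationally connected Galois covers with nonperfect group \cite{pukh20}, \cite{pukh21}, and that rationally connected cyclic covers of certain fibrations into Fano varieties come from the base \cite{pukh23}. Diller, Ji, and Riedl excluded rational multisections of degree two for conic bundles over $\bP^2$ with very general discriminant of degree at least $18$ \cite{DJR}. These Fano varieties and conic bundles are candidates for non-unirationality. Here we treat \emph{all} finite groups, on varieties that \emph{are} unirational.

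\begin{theo}
\label{thm.main}
For every $n\ge 3$ there is an integer $k_n$ with the following property. Let $f_0,f_1$ be general cubic forms in $4$ variables, and $h_0,h_1$ general forms of degree $k\ge k_n$ in $n-1$ variables. Then the $n$-dimensional variety
\begin{equation}
\label{eqn.main}
V:=\{h_0f_0+h_1f_1=0\}\subset \bP^{n-2}\times \bP^3
\end{equation}
is unirational, but not Galois unirational. Furthermore, there is no tower of Galois covers
\begin{equation}
\label{eqn.tower}
X_s\dra \cdots \dra X_1\dra X_0=V
\end{equation}
with $X_s$ rational. The same holds for a general hypersurface of bidegree $(k,3)$ in $\bP^1\times \bP^3$, with $k\ge k_3$.
\end{theo}

The generality conditions are explicit and Zariski open (Section~\ref{sec.appl}), so there are examples defined over $\bQ$.

These varieties are fibered in cubic surfaces. We show that every rationally connected Galois cover arises by base change (Theorem~\ref{thm.covers}), and that no base change is rational. There are three ingredients:
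\begin{itemize}
\item a cubic surface with Galois group $W(\sE_6)$ is not a nontrivial quotient of a geometrically rational surface (Section~\ref{sec.surfaces}),
\item a quantitative form of birational rigidity, which persists under base change (Section~\ref{sec.positivity}),
\item every finite quotient of a rationally connected variety has a fibration with birationally bounded fibers, the bound being independent of the group (Section~\ref{sec.quotients}).
\end{itemize}

\section{Generalities}
\label{sec.gen}

We use the following conventions:
\begin{itemize}
\item Varieties are irreducible, and defined over $\bC$ unless another field is named. Rational connectedness refers to a smooth projective model.
\item A \emph{fibration} is a dominant rational map whose generic fiber is geometrically irreducible, of positive dimension.
\item For finite $G\subset \Bir(X)$, we write $X/G$ for a model of the field of invariants.
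\item $W$ is the Weyl group $W(\sE_6)$, and $\Lambda$ its reflection representation over $\bQ$, which is irreducible of dimension $6$.
\item $W^+\subset W$ is the simple subgroup of index $2$. It fixes no nonzero vector of $\Lambda$, and its proper subgroups have index at least $27$ \cite{atlas}.
\end{itemize}

Let $K$ be the function field of a complex variety, and $F\subset \bP^3_K$ a smooth cubic surface, with hyperplane class $H$. The group $\Gal(\bar K/K)$ acts on
$$
\Pic(F_{\bar K})_{\bQ}=\bQ H\oplus \Lambda
$$
through a subgroup of $W$. If this subgroup is $W$, we say that $F$ has \emph{full Galois group}. In this case $\Pic(F)=\bZ H$, and we have the following theorems of Segre, Manin, and Iskovskikh (see \cite[Chapter 2]{KSC}, \cite{isk96}, and \cite{kollar}).

\medskip
\noindent
\textbf{(F1):} Every linear system on $F$ of positive dimension without fixed components is transformed, by some birational self-map of $F$ over $K$, into a system $\cM\subset |aH|$ with multiplicity at most $a$ at every geometric point. The pair $(F,\frac1a\cM)$ is then canonical.

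\medskip
\noindent
\textbf{(F2):} $F$ is not birational over $K$ to a conic bundle, and every smooth projective surface birational to $F$ over $K$ has a birational morphism to $F$.

\medskip
\noindent
\textbf{(F3):} If $F(K)\ne\emptyset$, then $F$ is unirational over $K$.

\begin{defi}
\label{defn.lefschetz}
A \emph{Lefschetz family} of degree $b\ge 1$ is a hypersurface
$$
Y\subset \bP^1\times \bP^3
$$
of bidegree $(b,3)$, flat over $\bP^1$, such that the discriminant of cubic surfaces pulls back to a reduced divisor on $\bP^1$.
\end{defi}

Lefschetz families form a dense open subset of $|\cO(b,3)|$. Since the discriminant has degree $32$, such a family has $32b$ singular fibers. Each has a single ordinary double point, and the local monodromy is a reflection in $W$.

We fix a Lefschetz family $Y$. By a \emph{base} we mean a pair $(S,\phi)$, consisting of a smooth projective rationally connected variety $S$ and a nonconstant morphism $\phi\colon S\to \bP^1$. We put
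$$
V_\phi:=S\times_{\bP^1}Y,\qquad \Phi:=\phi^*\cO_{\bP^1}(b),
$$
and let $\pi\colon V_\phi\to S$ be the projection.

\begin{lemm}
\label{lem.monodromy}
For every base $(S,\phi)$, the generic fiber of $\pi$ has full Galois group.
\end{lemm}

\begin{proof}
Suppose first that the monodromy group of $Y\to \bP^1$ is $W$. Let $\Gamma\subseteq W$ be the image of the absolute Galois group of $\bC(S)$, and $N:=[W:\Gamma]$. Then $\phi$ factors rationally through the cover $C\to \bP^1$ of degree $N$ attached to $\Gamma$. As $S$ is rationally connected, $C$ has genus $0$.

The reflections in $W$ are conjugate, so they all act on $W/\Gamma$ as products of the same number $r$ of disjoint transpositions. Six reflections generate $W$, and the action is transitive; hence $6r\ge N-1$. The Riemann--Hurwitz formula gives
$$
2(N-1)=32br\ge \tfrac{16}{3}(N-1),
$$
so that $N=1$.

It remains to justify the supposition. For $b=1$ it is classical: the universal smooth cubic surface has monodromy group $W$ \cite{harris}, and by Zariski's theorem so does a pencil transverse to the discriminant. Pulling back such a pencil by a general map $\bP^1\to\bP^1$ of degree $b$, we obtain a Lefschetz family of degree $b$, whose monodromy group is $W$ by the argument above. The space of Lefschetz families of degree $b$ is connected, and the monodromy group is locally constant on it.
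\end{proof}

The variety $V_\phi$ is a divisor of class $\Phi+3H$ in $S\times \bP^3$, flat over $S$, with normal integral fibers. So it is normal and Gorenstein, with
\begin{equation}
\label{eqn.canonical}
K_{V_\phi}=\pi^*(K_S+\Phi)-H.
\end{equation}
Prime divisors of $S$ pull back to prime divisors. With Lemma~\ref{lem.monodromy}, this shows that every Weil divisor on $V_\phi$ is linearly equivalent to $aH+\pi^*B$, for some $a\in\bZ$ and some divisor $B$ on $S$; in particular, it is Cartier.

For $l\ge 3$, the exact sequence
$$
0\to \Sym^{l-3}(\bC^4)\otimes \cO_S(-\Phi)\to \Sym^l(\bC^4)\otimes \cO_S\to \pi_*\cO(lH)\to 0
$$
presents $\pi_*\cO(lH)$ as a vector bundle, compatible with base change, whose rank and first Chern class are
\begin{equation}
\label{eqn.rank}
r_l:=\tfrac32\, l(l+1)+1\qquad\text{and}\qquad \tbinom l3\,\Phi.
\end{equation}

\section{Surfaces}
\label{sec.surfaces}

In this section, $K$ is the function field of a complex variety; in particular, $\bar K\cong\bC$ as abstract fields. Quotients of del Pezzo surfaces over nonclosed fields have been analyzed, group by group, in \cite{trepcubic} and \cite{trepdp}. We need a statement in the same spirit, for which we give a direct proof.

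\begin{prop}
\label{prop.surfaces}
Let $X$ be a geometrically rational surface over $K$, and $G$ a finite group of birational self-maps of $X$ over $K$. Suppose that $X/G$ is birational over $K$ to a smooth cubic surface $F$ with full Galois group. Then $G$ is trivial.
\end{prop}

\begin{proof}
We may assume that $X$ is smooth, projective, and $G$-minimal. By \cite{isk79}, it is a del Pezzo surface or a $G$-equivariant conic bundle. In the second case $X/G$ is birational to a conic bundle, contrary to \textbf{(F2)}. So $X$ is a del Pezzo surface. We write $\Gamma:=\Gal(\bar K/K)$, and indicate base change to $\bar K$ by a bar.

Let $Z\to X/G$ be the minimal resolution, and $\Sigma$ the set of exceptional curves on $\bar Z$. As representations of $\Gamma$,
\begin{equation}
\label{eqn.pic}
\Pic(\bar Z)_{\bQ}\cong \Pic(\bar X)^G_{\bQ}\oplus \bQ^{\Sigma}.
\end{equation}
By \textbf{(F2)}, the irreducible representation $\Lambda$ occurs on the left.

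We claim that it does not occur in $\bQ^\Sigma$. Let $E\in\Sigma$ lie over the singular point $z\in \bar X/G$, and let $x\in\bar X$ lie over $z$. By Chevalley's theorem, the stabilizer $G_x\subset \GL(T_x\bar X)$ is not generated by pseudoreflections. It is generated by elements of prime power order. So $x$ is an isolated fixed point of some $g\in G$ of prime power order. By Smith theory \cite[Chapter III]{bredon}, the number of components of $\bar X^g$ is at most the sum of the Betti numbers of $\bar X$, which is at most $11$. Since $g$ is defined over $K$, the $\Gamma$-orbit of $x$ consists of isolated fixed points of $g$. Thus the stabilizer $\Gamma_z$ has index at most $11$ in $\Gamma$.

The dual graph of a quotient surface singularity is a chain or a star with three arms. So the stabilizer $\Gamma_E$ has index at most $3$ in $\Gamma_z$. As $W^+$ has no proper subgroup of index at most $11$, the image of $\Gamma_z$ in $W$ contains $W^+$, and then so does the image of $\Gamma_E$. Hence $\Lambda^{\Gamma_E}=0$, and the claim follows by Frobenius reciprocity.

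By \eqref{eqn.pic}, there is a copy of $\Lambda$ in $\Pic(\bar X)^G_{\bQ}$, necessarily orthogonal to $K_X$. So $\bar X$ is a blowup of $\bP^2$ in $r\in\{6,7,8\}$ points in general position, and each $g\in G$ acts on $K_X^\perp$ as an element $w\in W(\sE_r)$ that fixes a $6$-dimensional subspace pointwise. Such an element lies in a parabolic subgroup of rank at most $r-6$.

The group $W(\sE_7)$ has a single conjugacy class of reflections, and $W(\sE_8)$ has a single class of parabolic subgroups of each of the types $\mathsf A_1$, $2\mathsf A_1$, $\mathsf A_2$ \cite{carter}. Therefore $w$ is conjugate to a permutation of the $r$ exceptional classes that fixes at least four of them. The Weyl group permutes the presentations of $\bar X$ as a blowup of $\bP^2$ in ordered points \cite[Chapter 8]{dolgachev}. For a suitable presentation, $g$ thus descends to an automorphism of $\bP^2$ fixing four points, no three collinear. So $g=1$.
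\end{proof}

\section{Positivity}
\label{sec.positivity}

Here we establish a form of birational rigidity for $V_\phi$. For sufficiently twisted and general cubic surface fibrations over $\bP^1$, with smooth total space, rigidity is due to Pukhlikov \cite{pukh98}. We have to allow bases of any dimension and arbitrarily ramified $\phi$. Our hypothesis is modeled on the one of Sarkisov for conic bundles \cite{sarkisov}. The combination of semipositivity with basis type divisors, used in the proof, is an idea from the work of Codogni and Patakfalvi on the CM line bundle \cite{CP}.

\begin{defi}
\label{defn.positive}
Let $q>0$. A base $(S,\phi)$ is \emph{$q$-positive} if there is a big and base point free divisor $L$ on $S$, such that
$$
K_S+\tfrac19\Phi-qL
$$
is pseudoeffective.
\end{defi}

\begin{rema}
\label{rem.inherit}
Let $\sigma\colon S'\to S$ be surjective and generically finite, with $S'$ smooth, projective, and rationally connected. Since $K_{S'}-\sigma^*K_S$ is effective, $q$-positivity passes from $(S,\phi)$ to $(S',\phi\circ\sigma)$, with the divisor $\sigma^*L$.
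\end{rema}

We will use three known results.

\medskip
\noindent
\textbf{(I):} Let $\cM$ be a linear system without fixed components on a smooth surface, and $c>0$. If $\frac1c\cM$ is not log canonical at a point, then two general members have intersection multiplicity greater than $4c^2$ at that point \cite[Thm.\ 3.1]{corti}.

\medskip
\noindent
\textbf{(W):} Let $\tau\colon Z\to S$ be a surjective morphism of smooth projective varieties, and $\Delta$ a $\bQ$-divisor on $Z$ with simple normal crossing support and coefficients in $[0,1]$. If $j$ is a positive integer and $j\Delta$ is integral, then
$$
\tau_*\cO_Z\bigl(j(K_Z-\tau^*K_S+\Delta)\bigr)
$$
is weakly positive \cite[Thm.\ 1.1]{fujino}. In particular, its first Chern class is pseudoeffective \cite{viehweg}.

\medskip
\noindent
\textbf{(K):} Let $F_0$ be a complex cubic surface with at most ordinary double points. Let $\delta_l(F_0)$ be the infimum of the log canonical thresholds of the \emph{basis type divisors}
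$$
\frac1{l r_l}\sum_{i=1}^{r_l}\dv(\sigma_i),
$$
where $(\sigma_i)$ runs over the bases of $H^0(F_0,\cO(lH))$ \cite{FO}. Then
$$
\lim_{l\to\infty}\delta_l(F_0)\ge 1.
$$
Indeed, $F_0$ has a K\"ahler--Einstein metric \cite{OSS}, so it is K-semistable \cite{berman}, and \cite[Thms.\ A and B]{BJ} apply.

\begin{prop}
\label{prop.positivity}
Let $(S,\phi)$ be a $q$-positive base, with $L$ as in Definition~\ref{defn.positive}. Let $\rho\colon Z\to S$ be a morphism from a smooth projective variety, birational to $V_\phi$ over $S$. Let $M$ be a base point free divisor on $Z$, nontrivial on the general fiber of $\rho$. Then
$$
K_Z+M-q\rho^*L
$$
is pseudoeffective.
\end{prop}

\begin{proof}
We call a prime divisor \emph{horizontal} if it dominates $S$, and \emph{vertical} otherwise.

\medskip
\noindent
\emph{Step 1: Models.}
By Abhyankar's inequality, the valuation of a vertical divisor of $Z$ restricts to a multiple of a divisorial valuation of $\bC(S)$ (cf.\ \cite[Lemma 2.45]{KM}). All but finitely many vertical divisors map onto divisors of $S$. So there is a smooth projective birational model $S'\to S$, on which the center of every vertical divisor of $Z$ is a divisor. We keep the notation $\Phi$ and $L$ for the pullbacks to $S'$, and let $\pi\colon V\to S'$ be the pullback of $Y$, with generic fiber $F$.

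We choose the birational map $Z\dra V$ over $S$ so that the transform
$$
\cM\subset |aH+\pi^*B|,\qquad a\ge 1,
$$
of $|M|$ satisfies the conclusion of \textbf{(F1)} on $F$. Let $\tilde Z$ be a smooth projective variety with birational morphisms
$$
\nu\colon \tilde Z\to Z,\qquad \mu\colon \tilde Z\to V,
$$
resolving this map, such that the $\mu$-exceptional divisors $E$ have simple normal crossings. We put $\tau:=\pi\circ\mu$ and write
$$
K_{\tilde Z}=\mu^*K_V+\sum_E \kappa_EE,\qquad
\nu^*M\sim \mu^*(aH+\pi^*B)-\sum_E m_EE,
$$
where $m_E$ is the multiplicity of $\cM$ along $E$. On $F$, the system $\frac1a\cM$ is canonical. By \textbf{(I)}, the system $\frac8{7a}\cM$ is log canonical on $F$, since $4(7a/8)^2>3a^2$. Thus
\begin{equation}
\label{eqn.horizontal}
m_E\le a\kappa_E\quad\text{and}\quad 8m_E\le 7a(\kappa_E+1),\quad\text{for horizontal $E$}.
\end{equation}

If $\tau(E)$ is a prime divisor $P\subset S'$, we put $\beta_E:=\ord_E(\tau^*P)\ge1$. For every prime divisor $P\subset S'$, let $\epsilon_P$ be the maximum of $0$ and the numbers
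$$
\frac{m_E/a-\kappa_E}{\beta_E},\qquad \tau(E)=P.
$$
Only finitely many $\epsilon_P$ are nonzero. In the next two steps we show that
$$
\Theta:=\tfrac89\Phi+\tfrac1aB-\sum_P\epsilon_PP
$$
is pseudoeffective.

\medskip
\noindent
\emph{Step 2: Direct images.}
Let $M_1$ and $M_2$ be general members of $\nu^*|M|$, and
$$
\Delta:=\frac4{7a}(M_1+M_2)+\sum_{E\text{ horizontal}}E.
$$
For $l\ge3$ divisible by $a$, the divisor $7l\Delta$ is integral. By \eqref{eqn.canonical},
$$
7l(K_{\tilde Z}-\tau^*K_{S'}+\Delta)\sim \mu^*N_l+\sum_E c_EE,\qquad
N_l:=lH+\pi^*\bigl(7l\Phi+\tfrac{8l}aB\bigr).
$$
Here $c_E\ge 0$ for horizontal $E$, by \eqref{eqn.horizontal}, and
$$
c_E=l(7\kappa_E-8m_E/a)\quad\text{for vertical $E$}.
$$
As $V$ is normal, we obtain an inclusion
$$
\cE_l:=\tau_*\cO\Bigl(\mu^*N_l+\sum_E c_EE\Bigr)\ \subseteq\ \cF_l:=\pi_*\cO(N_l),
$$
which is an equality at the generic point of $S'$. Let $\lambda_{l,P}$ be the length of $\cF_l/\cE_l$ at the generic point of $P$. By \textbf{(W)}, the class
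\begin{equation}
\label{eqn.psef}
c_1(\cF_l)-\sum_P\lambda_{l,P}P
\end{equation}
is pseudoeffective. By \eqref{eqn.rank},
\begin{equation}
\label{eqn.slope}
\lim_{l\to\infty}\frac{c_1(\cF_l)}{lr_l}=\bigl(\tfrac19+7\bigr)\Phi+\tfrac8aB=8\bigl(\tfrac89\Phi+\tfrac1aB\bigr).
\end{equation}

\medskip
\noindent
\emph{Step 3: Local estimate.}
We fix $P$ with $\epsilon_P>0$, and a divisor $E$ at which the maximum is attained. Let $u$ be a uniformizer of $\cO_{S',P}$. We choose a basis $(\sigma_i)$ of the stalk of $\cF_l$ over this ring, such that $(u^{n_i}\sigma_i)$ is a basis of the stalk of $\cE_l$. Then $\lambda_{l,P}=\sum_i n_i$, and
$$
\beta_En_i+\ord_E(\sigma_i)\ge -c_E.
$$
With $D:=\frac1{lr_l}\sum_i\dv(\sigma_i)$, summation gives
\begin{equation}
\label{eqn.sum}
\beta_E\,\frac{\lambda_{l,P}}{lr_l}\ge \frac{8m_E}a-7\kappa_E-\ord_E(D).
\end{equation}

Let $F_0$ be the geometric fiber of $\pi$ at the generic point of $P$. It is a cubic surface with at most one ordinary double point, over a field isomorphic to $\bC$, and $D$ restricts to a basis type divisor on it. We put $\gamma_l:=\min(1,\delta_l(F_0))$; by \textbf{(K)}, $\gamma_l\to1$. The pair $(F_0,\gamma_lD|_{F_0})$ is log canonical. By inversion of adjunction \cite{kawakita}, so is $(V,\pi^*P+\gamma_lD)$, near the fiber over the generic point of $P$. Hence
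$$
\kappa_E+1\ge \beta_E+\gamma_l\ord_E(D),
$$
and $\ord_E(D)\le \kappa_E/\gamma_l$. Now \eqref{eqn.sum} yields
$$
\liminf_{l\to\infty}\frac{\lambda_{l,P}}{lr_l}\ge 8\epsilon_P.
$$
We divide \eqref{eqn.psef} by $lr_l$ and use \eqref{eqn.slope}. Since the pseudoeffective cone is closed, it contains $\Theta$.

\medskip
\noindent
\emph{Step 4: Conclusion.}
By \eqref{eqn.canonical},
$$
K_{\tilde Z}+\tfrac1a\nu^*M-q\tau^*L\ \equiv\ \tau^*\bigl(K_{S'}+\tfrac19\Phi-qL\bigr)+\tau^*\Theta+\Xi,
$$
where
$$
\Xi:=\sum_E\Bigl(\kappa_E-\frac{m_E}a\Bigr)E+\sum_P\epsilon_P\tau^*P.
$$
The first two terms on the right are pseudoeffective, by Remark~\ref{rem.inherit} and Step 3. By \eqref{eqn.horizontal} and the definition of $\epsilon_P$, a component of $\Xi$ with negative coefficient has image of codimension at least $2$ in $S'$. By the choice of $S'$, it is contracted by $\nu$. So $\nu_*\Xi$ is effective, and
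$$
K_Z+\tfrac1aM-q\rho^*L
$$
is pseudoeffective. As $a\ge1$, the proposition follows.
\end{proof}

\begin{coro}
\label{cor.rigid}
Let $(S,\phi)$ be a $q$-positive base.
\begin{itemize}
\item[(i)] If $V_\phi$ is birational to a subvariety of degree $d$ in a projective space, then $q\le d(d-3)$. In particular, $V_\phi$ is not rational.
\item[(ii)] Every fibration $V_\phi\dra U$ with rationally connected general fiber factors through $\pi\colon V_\phi\to S$.
\end{itemize}
\end{coro}

\begin{proof}
(i) Let $Z$ be a smooth projective model with morphisms to $V_\phi$ and to the given subvariety, $M$ the pullback of the hyperplane class of the latter, and $n:=\dim Z\ge 3$. The intersection of the pullbacks of $n-1$ general hyperplanes is a smooth curve, birational to a curve of degree $d$. Its genus $g$ satisfies $2g-2\le d(d-3)$. A general member of $|\rho^*L|$ is not contracted by $|M|$, so $\rho^*L\cdot M^{n-1}\ge 1$. Proposition~\ref{prop.positivity} gives
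$$
q\le (K_Z+M)\cdot M^{n-1}\le (K_Z+(n-1)M)\cdot M^{n-1}=2g-2.
$$
For a rational variety we could take $d=1$, contradicting $q>0$.

(ii) We take $U$ projective, $Z$ a smooth projective model with morphisms to $V_\phi$ and $U$, and $M$ the pullback of a very ample divisor on $U$. There is a covering family of rational curves $C\subset Z$, contracted in $U$. We have $K_Z\cdot C<0$ and $M\cdot C=0$, so $K_Z+M-q\rho^*L$ is not pseudoeffective. By Proposition~\ref{prop.positivity}, $M$ is trivial on the general fiber of $\rho$, and this fiber maps to a point of $U$.
\end{proof}

\section{Quotients}
\label{sec.quotients}

Finite groups acting on rationally connected varieties of given dimension have unbounded order. Nevertheless, the quotients satisfy a uniform bound. Following Prokhorov and Shramov \cite{PS}, we combine the equivariant minimal model program with boundedness of Fano varieties. The passage from large abelian groups to tori also appears in \cite{xu} and \cite{moraga}.

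\begin{prop}
\label{prop.quotients}
For every $n\ge1$ there is an integer $d_n\ge1$ with the following property. Let $X$ be a rationally connected variety of dimension $n$, and $G\subset \Bir(X)$ a finite subgroup. Then there is a $G$-equivariant fibration $X\dra T$ with rationally connected general fiber, such that the general fiber of
$$
X/G\dra T/G
$$
is birational to a subvariety of degree at most $d_n$ in a projective space.
\end{prop}

We allow $T$ to be a point.

\begin{proof}
Throughout, ``bounded'' means bounded in terms of $n$. We regularize the action and run a $G$-equivariant minimal model program \cite{BCHM}, \cite{prokhorov}. So we may assume that $X$ is projective with terminal singularities, and that there is an equivariant contraction $X\to T$, with $\dim T<n$ and $-K_X$ relatively ample. The general fiber $X_t$ is a terminal Fano variety, hence rationally connected \cite{zhang}. Let $G_0$ be the kernel of the action on $T$. The general fiber of $X/G\to T/G$ is $X_t/G_0$.

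Terminal Fano varieties of dimension at most $n$ form a bounded family \cite{birkar}. Let $X_\eta$ be the generic fiber, over $K:=\bC(T)$. There are then bounded integers $j$ and $e$, such that
\begin{itemize}
\item $-jK_{X_\eta}$ is Cartier and very ample, of bounded degree,
\item the $K$-vector space $R:=H^0(X_\eta,-jK_{X_\eta})$ has bounded dimension,
\item $X_\eta$ is cut out by the space $I\subset \Sym^e(R)$ of all forms of degree $e$ vanishing on it.
\end{itemize}
The group $G$ acts semilinearly on $R$. The subgroup $G_0$ acts linearly, and embeds in $\PGL(R)$. By Jordan's theorem, $G_0$ has an abelian subgroup of bounded index. By the theorem of Chermak and Delgado \cite[Thm.\ 1.41]{isaacs}, it has a characteristic abelian subgroup $A$ of bounded index. Thus $A$ is normal in $G$.

Let $R=R_1\oplus\dots\oplus R_s$ be the decomposition into nonzero eigenspaces for $A$, and let the complex torus $\bD:=\bG_m^s$ act by scaling the summands. Since $G$ permutes the summands, it normalizes $\bD$, and also the subgroup $\bD'\subseteq\bD$ that preserves $X_\eta$. The group $\bD'$ is the stabilizer of the line
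$$
\textstyle\bigwedge^{\dim I}I\subseteq \bigwedge^{\dim I}\Sym^e(R).
$$
So it is the common kernel of the differences of the weights that occur in a generator of this line. These weights lie in a bounded subset of $\bZ^s$. Hence, for given $n$, there are only finitely many possibilities for $\bD'$. We note that $A$ embeds in the quotient $\bD'/\bG_m$ by the scalars.

\medskip
\noindent
\emph{Case 1: $\bD'/\bG_m$ is finite.} Then $|A|$ and $|G_0|$ are bounded. The norms
$$
\prod_{g\in G_0}g^*\ell,\qquad \ell\in H^0(X_t,-jK_{X_t}),
$$
span a base point free linear system of invariant sections, which separates $G_0$-orbits. It maps $X_t/G_0$ birationally onto a variety of bounded degree.

\medskip
\noindent
\emph{Case 2: The identity component $\bT$ of $\bD'/\bG_m$ is nontrivial.} The torus $\bT$ acts faithfully on a dense open subset of $X$, and is normalized by $G$. We replace $X\to T$ by the rational quotient $X\dra X/\bT$. This is a $G$-equivariant fibration, whose general fiber is a free orbit $O\cong\bG_m^c$, with $1\le c\le n$. The corresponding fiber of $X/G$ is birational to the quotient of $O$ by a finite subgroup of $\bG_m^c\rtimes\GL_c(\bZ)$.

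The quotient of $O$ by the translations in this subgroup is again isomorphic to $\bG_m^c$. The remaining group $\Gamma$ maps injectively to $\GL_c(\bZ)$. There are finitely many conjugacy classes of finite subgroups of $\GL_c(\bZ)$. For each, the lifts to $\bG_m^c\rtimes\GL_c(\bZ)$ are classified, up to conjugation by translations, by the finite group $H^1(\Gamma,(\bC^\times)^c)$. So only finitely many varieties arise as fibers in this case.
\end{proof}

\section{Galois covers}
\label{sec.covers}

We put
$$
q_n:=d_n^2,
$$
with $d_n$ as in Proposition~\ref{prop.quotients}.

\begin{theo}
\label{thm.covers}
Let $n\ge3$, and let $(S,\phi)$ be a $q_n$-positive base of dimension $n-2$. Let $X\dra V_\phi$ be a Galois cover, with $X$ rationally connected. Then there is a Galois cover $\sigma\colon S'\to S$, with $S'$ smooth, projective, and rationally connected, such that $X$ is birational to $V_{\phi\circ\sigma}$ over $V_\phi$.
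\end{theo}

\begin{proof}
Let $G$ be the Galois group, $X\dra T$ a fibration as in Proposition~\ref{prop.quotients}, and $U$ a projective model of $T/G$. The fibration $V_\phi\dra U$ has rationally connected general fiber. By Corollary~\ref{cor.rigid}(ii), it factors through a rational map $S\dra U$. By Remark~\ref{rem.inherit}, we may blow up $S$ and assume that this is a morphism.

Let $u\in U$ be very general. The fiber $S_u$ is smooth. It is irreducible and rationally connected, as it is dominated by the fiber of $V_\phi$ over $u$. Suppose that $\dim S_u>0$. Restriction to a very general fiber preserves bigness and pseudoeffectivity. So $L|_{S_u}$ is big and base point free, and
$$
K_{S_u}+\tfrac19\Phi|_{S_u}-q_nL|_{S_u}
$$
is pseudoeffective. Since $K_{S_u}$ is not pseudoeffective, the restriction $\phi_u$ of $\phi$ to $S_u$ is nonconstant. Thus $(S_u,\phi_u)$ is a $q_n$-positive base. But $V_{\phi_u}$ is the fiber of $V_\phi$ over $u$, which is birational to a variety of degree at most $d_n$. This contradicts Corollary~\ref{cor.rigid}(i).

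Hence $S\to U$ is birational, i.e., $\bC(S)=\bC(T)^G$. Let $S'$ be a smooth projective model of $T$ with a morphism $\sigma$ to $S$. It is a Galois cover of $S$, and it is rationally connected because $X$ is. Let $G_0$ be the kernel of the action of $G$ on $T$. By Galois theory,
$$
\bC(X)^{G_0}=\bC(V_\phi)\cdot\bC(T)=\bC(V_{\phi\circ\sigma}).
$$
The generic fiber of $X\dra T$ is a geometrically rational surface over $\bC(T)$, with a faithful birational action of $G_0$. The quotient is birational to the generic fiber of $V_{\phi\circ\sigma}\to S'$, which has full Galois group by Lemma~\ref{lem.monodromy}. By Proposition~\ref{prop.surfaces}, $G_0$ is trivial.
\end{proof}

\begin{coro}
\label{cor.tower}
Let $(S,\phi)$ be a $q_n$-positive base of dimension $n-2$. Then $V:=V_\phi$ has no tower of Galois covers \eqref{eqn.tower} with $X_s$ rational.
\end{coro}

\begin{proof}
If $X_s$ is rational, then every $X_i$ is rationally connected. By Theorem~\ref{thm.covers}, Remark~\ref{rem.inherit}, and induction, $X_i$ is birational to $V_{\phi_i}$ for some $q_n$-positive base $(S_i,\phi_i)$. For $i=s$, this contradicts Corollary~\ref{cor.rigid}(i).
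\end{proof}

\section{Applications}
\label{sec.appl}

We now prove Theorem~\ref{thm.main}, with
$$
k_n:=9(q_n+n-1).
$$
By Corollary~\ref{cor.tower}, it suffices to show that each of the varieties in the theorem is unirational, and birational to $V_\phi$ for a $q_n$-positive base.

\medskip
\noindent
\textbf{Arbitrary dimension:}
Let $k\ge k_n$. The generality conditions are:
\begin{itemize}
\item $Y:=\{t_0f_0+t_1f_1=0\}\subset \bP^1\times\bP^3$ is a Lefschetz family,
\item the scheme $\{h_0=h_1=0\}\subset\bP^{n-2}$ is smooth of codimension $2$ (empty, if $n=3$).
\end{itemize}
Let $S$ be the blowup of this scheme, with exceptional divisor $E$, and let $L$ be the pullback of a hyperplane. We take $\phi:=(h_0:h_1)$. Then $V_\phi$ is birational to the variety \eqref{eqn.main}. We have
$$
K_S=-(n-1)L+E,\qquad \Phi=kL-E,
$$
so that
$$
K_S+\tfrac19\Phi=\bigl(\tfrac k9-n+1\bigr)L+\tfrac89E,
$$
and $(S,\phi)$ is $q_n$-positive.

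Any common zero of $f_0$ and $f_1$ in $\bP^3$ gives a section of $V_\phi\to S$. By \textbf{(F3)}, the generic fiber is unirational over $\bC(S)$. As $S$ is rational, $V_\phi$ is unirational.

\medskip
\noindent
\textbf{Hypersurfaces in $\bP^1\times\bP^3$:}
Let $Y$ be any Lefschetz family of degree $k\ge k_3$. We take $S:=\bP^1$ and $\phi:=\mathrm{id}$, so that $V_\phi=Y$. The class $K_S+\frac19\Phi$ has degree $\frac k9-2\ge q_3$, so the base is $q_3$-positive. The generic fiber has a rational point by Tsen's theorem, and $Y$ is unirational by \textbf{(F3)}. This completes the proof of Theorem~\ref{thm.main}.

\begin{rema}
By Corollary~\ref{cor.rigid}(i), the examples in a given dimension belong to infinitely many birational types, as $k$ grows. By Theorem~\ref{thm.covers} and Corollary~\ref{cor.rigid}(ii), they are not birational to quotients of rationally connected conic bundles by finite groups of birational self-maps, either.
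\end{rema}

\begin{rema}
The constant $k_n$ comes from the boundedness of Fano varieties, and we have not made it explicit. The argument does not decide whether $V\times\bP^m$ is Galois unirational for some $m\ge1$. Nor does it apply to quotients by algebraic groups of positive dimension, which are also considered in \cite{BT}.
\end{rema}

\end{document}
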